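# Semicanonical bases, monodromy, and the conjectures of Lusztig and Geiss–Leclerc–Schröer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the coefficients of the canonical basis in the semicanonical basis are, up to sign, traces of monodromy on vanishing cycles. This proves one inclusion of the Geiss–Leclerc–Schröer conjecture on singular supports for all Dynkin quivers. We disprove the other inclusion in type $D_{18}$. We also disprove Lusztig's conjecture on the semicanonical basis of a Weyl group, already in type $B_3$.

## 1. Introduction

We work over $\mathbb C$ in two settings. In each, a group $G$ acts on a smooth variety $E$ with finitely many orbits and connected stabilizers. Write $\Lambda_S$ for the conormal bundle of an orbit $S$.

**Quivers.** Here $E$ is a representation space of a Dynkin quiver. Conormal vectors $(x,\xi)$ are modules over the preprojective algebra $\Pi$. Given a word $(i_1,\dots,i_r)$, let $Y$ consist of pairs $(x,F)$, where $F$ is an $x$-stable flag whose $j$th subquotient is concentrated at $i_j$ and has prescribed dimension.

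**Weyl groups.** Here $E=\mathcal B\times\mathcal B$, with $\mathcal B$ the flag variety of a simple group $G$. Conormal vectors are the points $(B,B',e)$, $e\in\mathfrak n_B\cap\mathfrak n_{B'}$, of the Steinberg variety. Let $Y$ consist of galleries $(B_0,\dots,B_r)$ in which $B_{j-1},B_j$ lie in a minimal parabolic of type $i_j$.

In both settings $Y$ is smooth and the natural map $\pi:Y\to E$ is proper. The functions $\pi_*1$ span the invariant constructible functions on $E$. Consider the scheme
$$Z=Z(x,\xi)=\{y\in\pi^{-1}(x):\xi\circ d\pi_y=0\}.$$
For quivers it parametrizes flags of $\Pi$-submodules. For Weyl groups it parametrizes galleries from $B$ to $B'$ with $e$ in the nilradical of each of the $r$ parabolics. Lusztig's semicanonical basis $(f_S)$ [L1–L3] is characterized by
$$\pi_*1=\sum_S\chi(Z(x_S,\xi_S))\,f_S,\qquad (x_S,\xi_S)\in\Lambda_S\text{ general}.$$

The canonical basis is $b_O=(-1)^{\dim O}\chi(IC_O)$. Write
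$$b_O=\sum_S c_{S,O}f_S,\qquad CC(IC_O)=\sum_S m_{S,O}[\overline{\Lambda_S}].$$

Lusztig [L2, 4.17] conjectured that, for Weyl groups, $(f_S)$ agrees with the basis given by the components of the Steinberg variety [KL]. In terms of characteristic cycles [Gi], this says
$$c_{S,O}=(-1)^{\dim O-\dim S}m_{S,O}.\tag{M}$$
For Dynkin quivers, Geiss, Leclerc and Schröer [GLS1, §1.5] conjectured
$$c_{S,O}\ne0\iff\Lambda_S\subset SS(IC_O).\tag{S}$$

**Previous results.** The two bases coincide in type $A_n$ for $n\le4$, and (S) holds for the Kashiwara–Saito example in type $A_5$ [GLS1, KS]. Deng and Xu [DX] formulated (M) for type $A$ quivers, reduced it to a statement about nearby cycles, and proved it in type $A_2$. Fang, Lan and Xiao [FLX] compared the two bases through their crystal structures. Hennecart [He] showed that characteristic cycles respect convolution. I know of no earlier general proof of either implication in (S), and no earlier counterexample in these two settings.

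Let $\Phi_{S,O}$ be the Morse group of $IC_O$ at a general point of $\Lambda_S$. It has dimension $m_{S,O}$ and carries a monodromy operator $T$ (see §2).

**Theorem A.** In both settings,
$$c_{S,O}=(-1)^{\dim O-\dim S}\operatorname{tr}(T\mid\Phi_{S,O}).$$
Hence $|c_{S,O}|\le m_{S,O}$. In particular, "$\Rightarrow$" holds in (S), and $b_O=f_O$ whenever $SS(IC_O)$ is irreducible.

For quivers, (M) holds at $S$ if the general module in $\Lambda_S$ is gradable with $x$ in degree $0$ and $\xi$ in degree $1$. This covers all components with a dense orbit, and all components in type $A_n$ for $n\le5$.

**Theorem B.** Lusztig's conjecture (M) is false in types $B_n$ ($n\ge3$), $C_n$ ($n\ge4$), $D_n$ ($n\ge6$), $F_4$, $E_7$ and $E_8$.

**Theorem C.** The Geiss–Leclerc–Schröer conjecture (S) is false. For a quiver of type $D_{18}$ there are orbits $S,O$ with $m_{S,O}=16$ and $c_{S,O}=0$.

Neither conjecture is decided here in type $A$ of arbitrary rank.

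**Method.** The gradable case of Theorem A uses the technique of Ding, Xiao and Xu [DXX]: structure constants are Euler characteristics of varieties of filtrations, and these are computed on the fixed points of a $\mathbb C^*$-action. When a suitable action exists, this proves (M). The trace formula rests on A'Campo's theorem. Monodromy traces are used for a different purpose in [Fe]. Section 4 also borrows the translation of flags into quiver Grassmannians from [GLS3], and general presentations from [DF].

## 2. The trace formula

Normalize vanishing cycles by the triangle $\phi_gK\to K|_{g=0}\to\psi_gK$. We use the following standard facts [Di, Sch]. The functor $\phi_g$ preserves perversity and commutes with duality, proper direct image, smooth pullback, and restriction to a general member of a family. On a smooth variety, the eigenvalues of $T$ on $\phi_h\mathbb C$ are roots of unity.

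Choose an affine-space slice $N$ transverse to $S$, with origin $x$. View a general conormal vector $\xi$ as a linear function on $N$. Then $x$ is an isolated stratified critical point of $\xi$. Put
$$\mu_S(K)=\phi_\xi(K|_N)_x.$$
The complex $\mu_S(IC_O)$ is the space $\Phi_{S,O}$ placed in degree $-\dim S$. Also $\Phi_{S,S}=\mathbb C$, with $T=1$.

By equivariance, $Y_N=\pi^{-1}(N)$ is smooth of dimension $\dim Y-\dim S$ near $\pi^{-1}(x)$. Put $h=\xi\circ\pi$ on $Y_N$. Its critical points over $x$ are the points of $Z$, so
$$\mu_S(R\pi_*\mathbb C)=R\Gamma(Z,\phi_h\mathbb C).\tag{1}$$

### Proof of Theorem A

A'Campo's theorem [AC] says that at a critical point of a function on a smooth variety, the monodromy of the Milnor fibre has Lefschetz number $0$. This is also true if $h$ vanishes identically, since the fibre is then empty. Thus $T$ has Lefschetz number $1$ on every stalk of $\phi_h\mathbb C$ along $Z$.

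Decompose into generalized eigenspaces and integrate over $Z$. The Lefschetz number of $T$ on (1) is then $\chi(Z)$.

By the decomposition theorem [BBD], $R\pi_*\mathbb C$ is a sum of shifts of the $IC_O$. Hence the linear form
$$b_O\longmapsto(-1)^{\dim O-\dim S}\operatorname{tr}(T\mid\Phi_{S,O})$$
takes $\pi_*1$ to $\chi(Z)$. It is therefore the coefficient of $f_S$. Every $IC_O$ occurs in some $R\pi_*\mathbb C$, so the eigenvalues of $T$ on $\Phi_{S,O}$ are roots of unity. This gives the inequality.

Now suppose $(x,\xi)$ is gradable. A cocharacter of $G$ then fixes $x$ and scales $\xi$ with weight one. Choose $N$ stable under it. The function $z\mapsto\chi((\phi_h\mathbb C)_z)$ is $\mathbb C^*$-invariant, so its integral over $Z$ equals its integral over $Z^{\mathbb C^*}$.

At a fixed point, the circle action trivializes the Milnor fibration. There $T=1$, and the stalk has Euler characteristic $1$. Thus (1) has Euler characteristic $\chi(Z^{\mathbb C^*})=\chi(Z)$. Repeating the argument above with dimensions in place of traces gives (M).

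If $(x,\xi)$ has dense orbit, the group $\{(g,t):g(x,\xi)=(x,t\xi)\}$ surjects onto $\mathbb C^*$. Its kernel $\operatorname{Aut}(x,\xi)$ is connected, so the surjection splits on a maximal torus. This provides a grading. In type $A_n$, $n\le5$, general modules are gradable because they come from the Galois covering [GLS1, §§9–10]. ∎

We need to recover information about $h$ from the scheme $Z$. Let $\mathcal Z$ be the critical scheme of $H(y,\eta)=\eta(\pi(y))$ on $Y_N\times N^*$. Its fibre over $\xi$ is $Z$.

Behrend [Be, §1] attaches to each scheme a constructible function $\nu$. It is preserved by smooth pullback, up to the sign $(-1)^{\text{relative dimension}}$. On a critical scheme it is the Euler characteristic of the perverse sheaf of vanishing cycles.

**Lemma 1.** Let $\xi$ be general.

(a) We have $\chi((\phi_h\mathbb C)_z)=\pm\nu_{\mathcal Z}(z,\xi)$, with sign independent of $z$.

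(b) Where $Z_{\rm red}$ is smooth, the normal Hessian of $h$ along $Z_{\rm red}$ has cokernel $\mathcal I/\mathcal I^2$, where $\mathcal I$ is the nilradical of $\mathcal O_Z$.

*Proof.* For (a), restrict $\phi_H\mathbb C$ to a general fibre.

For (b), $\mathcal Z_{\rm red}\to N^*$ is flat with reduced fibres near $\xi$, so it is smooth at the points in question. Choose coordinates $(t,y,\eta)$ with $\mathcal Z_{\rm red}=\{y=0\}$. Then $H\in(y)^2$. Modulo $(y)^2$, the derivatives in $t$ and $\eta$ vanish, and those in $y$ are given by the normal Hessian. ∎

## 3. Proof of Theorem B

Suppose $Z$ has an isolated reduced point and $\dim Y-\dim S$ is odd. By Lemma 1(b), $h$ is locally a sum of an odd number of squares. This point contributes a summand of (1) with $T=-1$. Some $\Phi_{S,O}$ therefore has eigenvalue $-1$, and (M) fails by Theorem A.

We construct such points in $SO_7$, $Sp_8$ and $SO_{12}$. Use the standard numbering of simple reflections and isotropic flags $V_1\subset V_2\subset\cdots$.

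| Type | $r$ | $s$ | $c$ | Word | Position $S$ | $\dim Y-\dim S$ |
|---|---|---|---|---|---|---|
| $B_3$ | 1 | $s_2$ | $s_3$ | $csc\,s_1\,sc$ | $csc$ | 3 |
| $C_4$ | 2 | $s_4$ | $s_3$ | $csc\,s_2s_1s_2\,s_3\,sc$ | $s_1csc$ | 5 |
| $D_6$ | 2 | $s_4$ | $s_3s_5s_6$ | $csc\,s_2s_1s_2\,s_3\,sc$ | $s_1csc$ | 7 |

**The word $cscsc$.** First work in the group of $V'=V_r^\perp/V_r$, of type $B_2=C_2$ or $D_4$. Identify parabolics of the type generated by the letters of $c$ with isotropic subspaces $P\subset V'$. These are lines in the first row of the table and planes in the others.

A minimal parabolic $P_s$ defines a projective line $\mathbb L$ of such subspaces. Choose distinct $P_0,P_1\in\mathbb L$. General Borel subgroups of $P_0$ and $P_1$ are in position $csc$, with conormal space $\mathfrak e=\mathfrak n_{P_0}\cap\mathfrak n_{P_1}$. Let $e'\in\mathfrak e$ be general.

- In type $B_2$, $\mathfrak n_{P_0}=\operatorname{Sym}^2\mathbb C^2$ and $\mathfrak e$ is the highest root space. The $P_0$-orbit of $e'$ has dimension $2$.
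- In type $D_4$, $\mathfrak n_{P_0}=(\mathbb C^2)^{\otimes3}\oplus\mathbb C$ and $\mathfrak e$ is spanned by the five highest root spaces. The image of $e'$ in the first summand is a general tangent vector to the Segre cone, with orbit of dimension $7$. The $P_0$-orbit of $e'$ has dimension $8$.

In both cases $\mathfrak e$ is $P_s$-stable. Hence $e'\in\mathfrak n_{P_s}$, and $e'\in\mathfrak n_P$ for all $P\in\mathbb L$. The tangent space at $P_0$ of the scheme $\{P:e'\in\mathfrak n_P\}$ is dual to $\mathfrak n_{P_0}/[\mathfrak p_0,e']$, which has dimension one. So this scheme coincides with $\mathbb L$ near a general point of $\mathbb L$.

A gallery of type $cscsc$ has a middle subspace $P$. The middle factor $c$ imposes $e'\in\mathfrak n_P$. If $P\ne P_0,P_1$, the gallery is determined by $P$, also infinitesimally, because $cs$ is reduced and minimal in its coset. For $P\in\mathbb L$ all remaining conditions hold. Thus the gallery scheme is isomorphic to $\mathbb L$ near a general point of $\mathbb L$.

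**The full words.** A general conormal vector in the larger group consists of $e'$ and a general element of the nilradical of the stabilizer of $V_r$. The latter includes a general linear map $u:V'\to V_r$.

In type $B_3$, both ends have the same $V_1$, and $s_1$ occurs once. So $V_1$ is constant along the gallery, and the letter $s_1$ imposes $u(P)=0$. This cuts $\mathbb L$ transversally in one general point.

In the other two types, the ends have the same $V_2$ and distinct lines $V_1,V_1'$. The subword $s_2s_1s_2$ forces the intermediate plane to be $V_1+V_1'=V_2$. The extra letter $s_3$ adds a freely chosen line $\ell\subset P$, and the two letters $s_2$ impose $u(\ell)=0$. As $P$ runs through the pencil $\mathbb L$, the pairs $(P,\ell)$ map birationally onto a projective plane. The equation $u(\ell)=0$ cuts out one reduced general point.

In each case we have the required point. The same words work in any group having one of these Levi types, which gives the stated list. ∎

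## 4. Proof of Theorem C

We build a module in type $D_{17}$ whose scheme of flags is a surface. Adding one vertex cuts this surface down to an elliptic curve. The curve has Euler characteristic zero but nonzero vanishing cohomology, and we show that all of this cohomology belongs to a single $IC_O$.

### 4.1. Flags as quotient modules

Label $D_{17}$ by $0,0',1,\dots,15$, with $0,0'$ attached to the end $1$ of the chain $1,\dots,15$. Count $0'$ as even. Each $\Pi e_i$ is injective, with simple socle in path degree $30$.

Let $\Gamma$ be the quiver with vertices $i_m$, where $m\ge1$ and $i+m$ is odd. Its arrows are
$$z:i_m\to i_{m+2},\qquad \alpha:i_m\to j_{m-1}\quad(j\text{ adjacent to }i).$$
A *$\Gamma$-module* is a representation satisfying the preprojective relations and $z\alpha=\alpha z$, with spaces at $m\le0$ read as zero. These relations are the cyclic derivatives of the potential $\sum\pm z\alpha^*\alpha$.

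For $c=i_m$ put $V_c=\Pi e_i/\operatorname{rad}^m\Pi e_i$. A $\Pi$-module $M$ defines a $\Gamma$-module
$$\widetilde M_c=e_i\operatorname{soc}^mM=\operatorname{Hom}_\Pi(V_c,M),$$
with $z$ acting by inclusions.

Let $\mathbf w$ be the word that lists, for $m=1,\dots,32$, all $i$ with $i+m$ odd. A flag in $M$ for $\mathbf w$ is the same as a submodule $F\subset\widetilde M$ whose quotient is supported in $m\le30$. So the schemes $Z$ for $\mathbf w$ are the Grassmannians of quotients
$$Z_d=\operatorname{Quot}_d(\widetilde M).$$

For $m\le31$, the module $P_c=\widetilde V_c$ is the projective $\Gamma$-module at $c=i_m$. Indeed, its space at $j_{m'}$ consists of the elements of $e_j\Pi e_i$ of degrees $l$ with $m-m'\le l<m$. Given $v\in X_c$, the unique homomorphism sending $e_i$ to $v$ sends such an element $\gamma$ to $z^{(m'-m+l)/2}\gamma v$.

The module $\bigoplus_{m\le31}V_{i_m}$ has no self-extensions. It is a summand of the rigid module attached to the bipartite reduced word $\mathbf w$ [BIRS, GLS2].

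**Lemma 2.** Let $A_0,A_1$ be sums of these $V_c$, and suppose $A_1$ embeds in $A_0$. The cokernels $M$ of injections $\psi:A_1\to A_0$ are dense in some $\overline{\Lambda_S}$. Moreover, $\widetilde M=\operatorname{coker}(\widetilde A_1\to\widetilde A_0)$.

*Proof.* The last assertion follows from $\operatorname{Ext}^1(V_c,A_1)=0$.

Put $h_{ij}=\dim\operatorname{Hom}(A_i,A_j)$. Injections together with a graded basis of the cokernel form an irreducible variety of dimension $h_{10}+\dim G$. Its map to the variety of $\Pi$-modules has fibres of dimension at most
$$\dim\operatorname{Hom}(A_0,M)+h_{11}=h_{00}-h_{01}+h_{11}.$$
By [CB, Lemma 1] and rigidity, $h_{ij}+h_{ji}$ is the symmetric Euler form $(A_i,A_j)$. The image therefore has dimension at least $\dim G-\frac12(M,M)=\dim E$. ∎

### 4.2. Two Möbius bands

Let $\Sigma_1$ be the full subquiver of $\Gamma$ on the 19 vertices of the cycle
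$$\begin{aligned}
1_2&\to2_1\leftarrow3_2\leftarrow4_3\to4_5\to4_7\leftarrow3_8\leftarrow2_9\to1_8\to0'_7\\
&\leftarrow0'_5\to1_4\to2_3\leftarrow3_4\to3_6\leftarrow2_7\to1_6\to0_5\leftarrow0_3\to1_2.
\end{aligned}$$
Its remaining arrows $y_1,\dots,y_{19}$ are, in order,
$$\begin{gathered}
1_2\to1_4,\quad2_3\to1_2,\quad2_1\to2_3,\quad2_3\to3_2,\quad3_2\to3_4,\\
3_4\to4_3,\quad4_5\to3_4,\quad3_6\to4_5,\quad4_7\to3_6,\quad3_6\to3_8,\\
3_8\to2_7,\quad2_7\to2_9,\quad1_8\to2_7,\quad1_6\to1_8,\quad0'_7\to1_6,\\
1_6\to0'_5,\quad1_4\to1_6,\quad0_5\to1_4,\quad1_4\to0_3.
\end{gathered}$$
Each pair $y_j,y_{j+1}$ forms an oriented triangle with one arrow $a_j$ of the cycle. These are all the triangles, and they form a Möbius band. On representations that are one-dimensional at every vertex, the potential is
$$\mathcal W=\sum_{j\in\mathbb Z/19}\pm a_jy_jy_{j+1}.$$
Since 19 is odd, its Hessian in $y$ has determinant $\pm2\prod a_j$.

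Let $\Sigma_2$ be the translate of $\Sigma_1$ by $m\mapsto m+12$. Let $\Sigma$ be the full subquiver on $\Sigma_1$, $\Sigma_2$ and the vertices
$$5_8,\ 5_{10},\ 5_{12},\ 5_{14},\qquad 5_{20},\ 6_{21},\ \dots,\ k=15_{30}.$$
The extra vertices form a path joining the bands and a tail ending at $k$. Call the 16 extra arrows *bridges*.

Give weight $1$ to the four arrows entering $2_1$ and $2_{13}$, and call them *light*. Give the other 34 arrows $a_j$ and the bridges the weights $10^3,10^4,\dots,10^{52}$, and call them *heavy*. The arrows $y_j$ have weight $0$.

For a set $B$ of vertices, let $\theta(B)$ be the total weight leaving $B$ minus the total weight entering it. This is additive, and $\theta(\Sigma)=0$.

Call a $\Gamma$-module *thin* if its dimension vector is at most $\mathbf d=1_\Sigma$. Put $\theta(X)=\theta(\operatorname{supp}X)$. A thin module with support $\Sigma$ is *stable* if $\theta<0$ on all its nonzero proper submodules.

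**Lemma 3.**

(a) If $\varnothing\ne B\subsetneq\Sigma$, then $\theta(B)\ne0$. Moreover, $|\theta(B)|$ exceeds the number of moduli of indecomposable thin modules with support $B$.

(b) The moduli scheme $\mathcal M$ of stable modules has reduction $\mathbb P^1\times\mathbb P^1$. It is the product of two curves, each smooth over $\mathbb C^*$ and of the local form $\mathbb C[t,y]/(ty,y^2)$ at $0$ and $\infty$. The tautological bundles can be taken to be $\mathcal O(1,0)$ at $2_1$, $\mathcal O(0,1)$ at $2_{13}$, and trivial elsewhere.

*Proof.* Consider a critical point of $\mathcal W$ at which exactly $r$ of the $a_j$ vanish. If $r=0$, then $y=0$.

Otherwise the vanishing $a_j$ cut the cyclic sequence of the $y_j$ into $r$ intervals. On an interval of even size, the equations $\partial_y\mathcal W=0$ force $y=0$. On one of odd size, they have a line of solutions, whose nonzero members have both end entries nonzero. The equations $y_jy_{j+1}=0$ show that the number $q$ of intervals with $y\ne0$ satisfies $q\le r/2$.

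The corresponding stratum has dimension $19-r+q$. The orbit of an indecomposable module has dimension $18$. So for indecomposables $(r,q)$ is $(0,0)$, $(1,0)$ or $(2,1)$, and there is at most one modulus.

Next take an indecomposable module with support $\Sigma_1\setminus\{2_1\}$, and add the simple module at $2_1$. Then $a_2=a_3=y_3=0$, which forces $r-q\ge2$. The orbit has dimension $17$, so there are no moduli.

(a) If a heavy arrow enters or leaves $B$, then $|\theta(B)|\ge996$, while $\Sigma$ has only 92 arrows. Otherwise $B$ is a union of $\{2_1\}$, $\{2_{13}\}$ and their common complement, on which $\theta$ is $-2,-2,4$. Then $|\theta(B)|\ge2$, and there is at most one modulus by the counts above.

(b) A stable module is indecomposable. Its bridges are therefore nonzero, and its restriction to each band is indecomposable. A submodule of such a restriction extends to a submodule of the whole by adjoining the branches attached to it. The value of $\theta$ on this extension is the net weight of the arrows $a_j$ leaving the original submodule.

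Suppose $(r,q)=(2,1)$. The two vanishing $a_j$ divide the boundary cycle into two arcs. Rescaling one arc preserves the line of solutions $y$. Together with indecomposability, this shows that all nonzero $y_j$ point from one arc to the other, say to $B$. Each vanishing $a_j$ joins the two arcs and is composable with a nonzero $y$, so it leaves $B$. Thus $B$ destabilizes.

Suppose $r=1$ and the vanishing arrow is heavy. Take the light arrow with the same orientation around the cycle. The arc entered by the light arrow and left by the heavy one destabilizes.

Hence $y=0$, all heavy arrows are nonzero, and in each band some light arrow is nonzero. Conversely, such a module is stable: a nonzero proper submodule is either entered by a heavy arrow or supported in $\{2_1,2_{13}\}$.

Normalize the heavy arrows to $1$. The light arrows become homogeneous coordinates on $\mathbb P^1\times\mathbb P^1$. Where one of them vanishes, the determinant of $\mathcal W$ has a simple zero. There $\mathcal W$ is $ty^2$ plus a nondegenerate form, which gives the stated local ring. ∎

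### 4.3. The module

Let $\theta_0$ be $\theta$ with its value at $k$ increased by one. Put
$$A_1=\bigoplus_{\theta_0(c)<0}V_c^{-\theta_0(c)},\qquad A_0=I\oplus\bigoplus_{\theta_0(c)>0}V_c^{\theta_0(c)},$$
where $I$ is the injective hull of $A_1$. The socle of $A_1$ lies at even vertices, so $I$ is a sum of modules $V_{i_{31}}$. In particular, $\widetilde I$ has no nonzero maps to thin modules.

Let $M=(x,\xi)$ be the cokernel of a general $\psi:A_1\to A_0$. By Lemma 2 it is general in some $\Lambda_S$. Put $U=\widetilde M_k$. Paths of length 30 kill $e_{15}A_0$, so $U=e_{15}M$. For $u\in U$ put
$$Z_{d,u}=\{F\in Z_d:u\in F_k\}=\operatorname{Quot}_d(\widetilde M/\langle u\rangle).$$

**Lemma 4.**

(a) There is a morphism $Z_{\mathbf d}\to\mathcal M$ that is an isomorphism outside finitely many points of $(\mathbb C^*)^2$. Over $(\mathbb C^*)^2$, the scheme $Z_{\mathbf d}$ is a smooth surface, and the exceptional fibres are projective lines.

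(b) For general $u$, the reduction of $Z_{\mathbf d,u}$ is a smooth curve of genus one. It meets the boundary $D=(\mathbb P^1)^2\setminus(\mathbb C^*)^2$ transversally in eight smooth points of $D$.

(c) For $u$ outside a closed subset of codimension at least two, every thin $X$ with support different from $\Sigma$ satisfies
$$\dim\operatorname{Hom}(\widetilde M/\langle u\rangle,X)=\max_{X'\subset X}\theta(X').$$

*Proof.* Let $R_0,R_1$ be finite sums of projectives $P_c$. A map $\sigma:R_1\to R_0$ induces
$$\sigma_X:\operatorname{Hom}(R_0,X)\to\operatorname{Hom}(R_1,X).$$
Let $\vartheta(X)$ be the dimension of the source minus that of the target. Call a functional on the target *faithful* if it is nonzero on $\operatorname{Hom}(R_1,X')$ for every nonzero submodule $X'$. For fixed $X\ne0$:

1. The maps $\sigma$ for which $\ker\sigma_X$ contains a surjection have codimension at least $1-\vartheta(X)$.
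2. The maps $\sigma$ for which a faithful functional annihilates $\operatorname{im}\sigma_X$ have codimension at least $1+\vartheta(X)$.

Indeed, a given surjection imposes $\dim\operatorname{Hom}(R_1,X)$ independent linear conditions on $\sigma$. A given faithful functional imposes $\dim\operatorname{Hom}(R_0,X)$ of them. Now let these vary up to scalars.

If $\sigma_X$ is not injective, event 1 occurs for an indecomposable submodule of $X$. If it is not surjective, event 2 occurs for an indecomposable quotient.

(c) Apply this to $\sigma=(\psi,\tilde u):\widetilde A_1\oplus P_k\to\widetilde A_0$, where $\tilde u$ lifts $u$. Here $\vartheta=\theta$. By Lemma 3(a), outside codimension two, event 1 occurs for no indecomposable thin module with $\theta<0$, and event 2 occurs for none with $\theta>0$.

Choose $X'\subset X$ maximizing $\theta$. Its nonzero quotients have $\theta>0$, and the nonzero submodules of $X/X'$ have $\theta<0$. So $\sigma_{X'}$ is surjective and $\sigma_{X/X'}$ is injective. This gives the formula. Fixing a general $\psi$ preserves the codimension bound.

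(a) Now take $\sigma=\psi$, so $\vartheta=\theta_0$. The same two kinds of events are excluded for general $\psi$. Hence every quotient of $\widetilde M$ of dimension $\mathbf d$ is stable, and every nonzero map from $\widetilde M$ to a stable module is surjective. Thus $Z_{\mathbf d}$ is the scheme of lines in $\ker\psi_X$ over $\mathcal M$.

For stable $X$ we have $\theta_0(X)=1$, and $\psi_X$ can fail to be surjective only through event 2 for $X$ itself. This has codimension at least two. For general $\psi$ it therefore happens at finitely many points, none in $D$.

Over the torus, the total space of the schemes $Z_{\mathbf d}$, as $\psi$ varies, is smooth and irreducible. Its general fibre is thus a smooth surface, in which the exceptional locus has dimension at most one.

(b) The condition $u\in F_k$ defines a general member of a base-point-free linear system. By Bertini's theorem it cuts the reduced surface in a smooth curve, transverse to $D$ and avoiding the corners.

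Each exceptional line maps linearly and injectively to $\mathbb P(U^*)$, so it meets this curve once. The square matrix $(\psi,\tilde u)_X$ therefore has corank at most one, and the curve is isomorphic to the zero scheme of its determinant. By Lemma 3(b) and $\theta(2_1)=\theta(2_{13})=-2$, this zero scheme has bidegree $(2,2)$. ∎

### 4.4. Vanishing cohomology

On each $Z_d$, write $\varphi=\phi_h\mathbb C[\dim Y_N]$. This is a self-dual perverse sheaf.

**Lemma 5.**

(a) We have $H^{-1}(Z_{\mathbf d},\varphi)=0$.

(b) For general $u$, $H^*(Z_{\mathbf d,u},\varphi)$ has dimension $16$ and is concentrated in degree $-1$.

(c) If $d<\mathbf d$, the function $u\mapsto\chi(Z_{d,u},\varphi)$ is constant outside codimension two.

*Proof.* By Lemmas 1(b), 3(b) and 4(a), the normal Hessian along the reduction of $Z_{\mathbf d}$ is nondegenerate off $D$. Its cokernel is $\mathcal O/(t)$ near a smooth point of $D$, and $\mathcal O/(t)\oplus\mathcal O/(t')$ near a corner.

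Off $D$ we therefore have $\varphi=L[2]$, where $L$ is the rank-one local system given by the square root of the Hessian determinant. It has monodromy $-1$ around each boundary line.

At a smooth point of $D$, the splitting lemma gives $h=ty^2+q$ with $q$ nondegenerate. The Milnor fibre of $ty^2$ is homotopy equivalent to a circle, with canonical cohomology generator $dy/y$. So on the smooth part of $D$, the sheaf $\varphi$ restricts to $L'[1]$, where $L'$ is given by the square root of the discriminant of $q$.

On a boundary line near a corner, the Hessian has cokernel $\mathcal O\oplus\mathbb C$. Hence that discriminant has a simple zero at the corner, and $L'$ is nontrivial on each of the four boundary copies of $\mathbb C^*$.

(a) By duality it suffices to show that $H^1$ vanishes. We check each stratum.

- The torus minus the finite set has fundamental group $\mathbb Z^2$. Since $L$ is nontrivial, $H^3_c(L)\cong H^1(L)^*=0$.
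- The exceptional lines have $H^3(L)=0$.
- The boundary copies of $\mathbb C^*$ have $H^2_c(L')=0$.
- At the corners, the stalks vanish in positive degrees by perversity.

(b) The elliptic curve minus eight points contributes only $H^1_c(L)$, of dimension $8$. The eight points contribute one dimension each. Both contributions lie in degree $-1$.

(c) We first show that $\chi(\varphi_F)$ depends only on the quotient $X=\widetilde M/F$.

Let $\mathcal R_d$ be the representation scheme of $\Gamma$-modules of dimension $d$. Consider triples consisting of $X\in\mathcal R_d$, a surjection $\widetilde A_0\to X$, and a map $\psi$ killed by that surjection. They form a scheme smooth over $\mathcal R_d$, which is a torus torsor over the family of the schemes $Z_d$.

After choosing bases of cokernels, this family is pulled back from the universal flag scheme over $\Lambda_S$, along the generically smooth map in Lemma 2. The universal flag scheme is a fibre bundle over $S$ with fibre $\mathcal Z$. Lemma 1(a) and smooth invariance of $\nu$ now give
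$$\chi(\varphi_F)=\pm\nu_{\mathcal R_d}(X),$$
with constant sign.

Stratify the thin modules by which arrows vanish, and integrate over their isomorphism classes. The fibre of $Z_{d,u}$ over $X$ is the product, over the indecomposable summands $X_j$ of $X$, of
$$\mathbb P\operatorname{Hom}(\widetilde M/\langle u\rangle,X_j)\setminus\bigcup_{X'\subsetneq X_j}\mathbb P\operatorname{Hom}(\widetilde M/\langle u\rangle,X').$$
By inclusion–exclusion, its Euler characteristic is determined by the dimensions in Lemma 4(c). ∎

### 4.5. Isolating one simple perverse sheaf

We need a form of the usual triangularity of monomials. Fix a Dynkin quiver, a dimension vector and a word. The *type* $\delta$ of a flag is the list of dimensions of its members. Order types componentwise, and write $K_\delta=R\pi_*\mathbb C$.

The sum of two flags for the word is again one. If the general module in $\Lambda_O$ has a flag, let $\delta(O)$ be the type of its largest flag.

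**Lemma 6.** The type $\delta(O)$ determines $O$. If a shift of $IC_O$ occurs in $K_\delta$, then $\delta(O)$ is defined and $\delta\le\delta(O)$. Exactly one shift of $IC_O$ occurs in $K_{\delta(O)}$, with multiplicity one.

*Proof.* The modules whose largest flag has a given type form an irreducible set, if nonempty. This follows by induction on the word. They are the extensions of a module $M'$ by $S_{i_1}^a$, where $M'$ has the truncated type and satisfies the open condition $\operatorname{Hom}(S_{i_1},M')=0$. Under that condition the extension cocycles form a vector bundle. This proves the first assertion.

The second assertion follows from (1), since $\Phi_{O,O}\ne0$.

For the third, use descending induction on $\delta=\delta(O)$. At a general point of $\Lambda_O$ there is exactly one flag of type $\delta$. So $\mu_O(K_\delta)$ lies in one degree and has Lefschetz number $1$.

Suppose a summand $IC_{O'}$ with $O'\ne O$ contributed to it. Then $\delta(O')>\delta$, and by induction $\mu_O(K_{\delta(O')})\ne0$. By (1), the general module in $\Lambda_O$ would have a flag larger than its largest. Only $IC_O$ can therefore contribute, and the Lefschetz number shows that it occurs once. ∎

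**Completion of the proof.** Add a vertex $16$ of dimension one and an arrow $16\to15$. The new quiver has type $D_{18}$ and representation space $E\times U$. Insert the letter $16$ into $\mathbf w$ once, at step $m=31$. The new variety $Y$ is the vector bundle over the old one with fibre $\{u\in F_k\}$.

Let $\widehat S$ be the open orbit in $S\times U$. For general $u$, the covector $(\xi,0)$ at $(x,u)$ is general in $\Lambda_{\widehat S}$. Define a complex on $U$ by
$$\mathcal G(K)=\phi_\xi(K|_{N\times U})|_{\{x\}\times U}.$$
Its general stalk is $\mu_{\widehat S}(K)$. If $IC_O$ occurs in some $K_\delta$, its vanishing cycles near $\{x\}\times U$ are supported on $\{x\}\times U$. So $\mathcal G(IC_O)$ is a shifted perverse sheaf.

Let $\delta^+$ be the type of the largest flag of $M$, and put $K(d)=K_{\delta^+-d}$. After one common shift, proper base change and homotopy invariance give
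$$\mathcal G(K(d))_u=R\Gamma(Z_{d,u},\varphi),\qquad R\Gamma(U,\mathcal G(K(d)))=R\Gamma(Z_d,\varphi).\tag{2}$$

Suppose $IC_O$ occurs in $K(d)$ and $\mathcal G(IC_O)\ne0$. By Lemma 6, $\mathcal G(K_{\delta(O)})\ne0$, so $M$ has a flag of type $\delta(O)$. Hence $\delta(O)=\delta^+-d'$ with $0\le d'\le d$. Write $O=O_{d'}$.

*Claim: if $d<\mathbf d$, then $\mathcal G(IC_{O_d})$ is a shifted constant sheaf outside codimension two.*

By Lemma 5(c), Lemma 6 and induction on $d$, its stalk Euler characteristic is constant outside codimension two. Its characteristic cycle therefore contains no conormal bundle of a divisor. Being perverse up to shift, it is a shifted local system outside codimension two. That open subset of $U$ is simply connected, which proves the claim.

Suppose such a summand contributed to the general stalk of $\mathcal G(K(\mathbf d))$. By Lemma 5(b) it would contribute in degree $-1$, in the normalization (2). For a perverse sheaf on $U$, removing a closed subset of codimension two does not change $H^{-\dim U}$. The summand would thus have nonzero global cohomology in degree $-1$. This contradicts (2) and Lemma 5(a).

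Consequently the whole of $\mu_{\widehat S}(K(\mathbf d))$ comes from the single summand $IC_O$ with $O=O_{\mathbf d}$. Lemma 5(b) gives $m_{\widehat S,O}=16$. Theorem A and Lemma 4(b) give
$$c_{\widehat S,O}=\pm\chi(Z_{\mathbf d,u})=0.\qquad∎$$
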